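\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hydrodynamic limit of the XXZ spin chain with domain wall initial state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hydrodynamic limit for the unitary evolution of the XXZ spin chain from the domain wall state, for every anisotropy $\Delta=\cos\gamma\in(-1,1)$. The limit is the one predicted by Collura, De Luca, and Viti from generalized hydrodynamics. It depends on the denominator of $\gamma/\pi$, and so is discontinuous at a dense set of values of $\Delta$. We also find the limiting densities of Bethe strings on a half-line.

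The proof uses the commuting row operators of the higher spin six vertex model, whose eigenfunctions are spin Hall--Littlewood functions. We show that their joint spectrum consists of strings. Conservation laws then bound the height function from below. A matching upper bound comes from approximating the time evolution by a polynomial in the row operators. No form of local equilibrium or of the string hypothesis is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

This paper is about the real time evolution of the spin-$\frac12$ XXZ chain
\begin{equation*}
H=\sum_{x\in\ZZ}\mathsf h_x,\qquad
\mathsf h_x=S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta\bigl(S^3_xS^3_{x+1}-\tfrac14\bigr),
\end{equation*}
where $\Delta=\cos\gamma$ and $0<\gamma<\pi$. We regard down spins as particles. Then $H$ is conjugate to a multiple of the ASEP generator with complex asymmetry $q=e^{2i\gamma}$. Its eigenfunctions are the spin-$\frac12$ case of the spin Hall--Littlewood functions \cite{Bor,BP}.

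One-time probabilities in ASEP are linear in the eigenfunctions, and this underlies their asymptotic analysis \cite{TW}. Quantum probabilities are bilinear, as are two-time probabilities in ASEP. The Cauchy identity of \cite{CCP,Pet} evaluates the bilinear sums as Izergin--Korepin determinants. Petrov \cite{Pet} obtained a two-time formula for ASEP in this way, and left open whether such formulas can yield asymptotics. Saenz, Tracy, and Widom \cite{STW} applied the same identity to the leftmost particle of the XXZ chain; see also \cite{Ste,Kra}.

Here we consider the bulk of the particles, where the first question is the law of large numbers. For exclusion processes it is settled by coupling arguments going back to Rost \cite{Ros}. These are not available for a unitary evolution. The expected answer is given by \emph{generalized hydrodynamics} \cite{BCDF,CDY}, which postulates local equilibrium with respect to infinitely many conserved charges. Parts of this theory have been proved for classical systems, including hard rods \cite{BDS}, the box-ball system \cite{CS}, and the Toda lattice \cite{Agg}. For quantum spin chains there is a general result on the linearized equations \cite{Doy}.

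Collura, De Luca, and Viti \cite{CDV} solved the equations of generalized hydrodynamics for the domain wall state at rational $\gamma/\pi$, and proposed the irrational case as a limit. Their answer depends on the arithmetic of $\gamma$. At $\Delta=0$ it reduces to the free fermion result of \cite{ARRS}. We are not aware of an earlier proof for any other $\Delta\in(-1,1)$.

\subsection{Hydrodynamic limit}

Start the chain with the sites $x\ge1$ occupied and the sites $x\le0$ empty. Let $\mathbb P_t$ be the law of the particle configuration measured at time $t$. The \emph{height function} $\hh(x)$ is the number of particles in $(-\infty,x]$.

We speak of the \emph{rational case} if $\gamma/\pi$ is rational, and then $P\ge2$ denotes its denominator in lowest terms. Otherwise we are in the \emph{irrational case}. Put $\mathsf d(u)=0$ for $u<-\sin\gamma$ and $\mathsf d(u)=1$ for $u>\sin\gamma$. For $|u|\le\sin\gamma$ put
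\begin{equation*}
\mathsf d(u)=
\begin{cases}
\dfrac12+\dfrac{P}{2\pi}\arcsin\Bigl(\dfrac{u\sin(\pi/P)}{\sin\gamma}\Bigr)&\text{in the rational case},\\[9pt]
\dfrac12+\dfrac{u}{2\sin\gamma}&\text{in the irrational case}.
\end{cases}
\end{equation*}

\begin{theorem}\label{thm:main}
For every $\gamma\in(0,\pi)$ and $v\in\RR$,
\begin{equation*}
\lim_{t\to\infty}\mathbb E_t\left|\frac{\hh(\lfloor vt\rfloor)}{t}-\mathcal H(v)\right|=0,
\qquad \mathcal H(v):=\int_{-\infty}^v\mathsf d(u)\,du .
\end{equation*}
\end{theorem}

Thus the magnetization averaged over macroscopic intervals converges in probability to the profile $\frac12-\mathsf d(x/t)$ of \cite{CDV}. The time averaged current through the origin converges to
\begin{equation*}
\mathcal H(0)=\frac{P}{2\pi}\tan\Bigl(\frac{\pi}{2P}\Bigr)\sin\gamma
\quad\text{(rational case)},\qquad
\mathcal H(0)=\frac{\sin\gamma}{4}\quad\text{(irrational case)}.
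\end{equation*}
This function of $\gamma$ is discontinuous exactly at the rational multiples of $\pi$.

\subsection{Densities of strings}

Generalized hydrodynamics is formulated in terms of bound states of particles, called \emph{strings}. A string has a type $s$, a length $d_s$, and a center $c\in\RR$. The definitions are in Sections \ref{sub:types} and \ref{sec:spectrum}. In the rational case there are two distinguished types $s_\pm$, whose lengths add up to $P$.

Let $\eta=\pi/P$ in the rational case and $\eta=0$ in the irrational case. Define
\begin{equation}\label{eq:rho}
\rho(c)=\frac{\sin\eta}{\eta}\,\frac1{\cosh2c+\cos\eta},\qquad
w(c)=v\rho(c)+\tfrac12\sin\gamma\,\rho'(c),
\end{equation}
where $\sin\eta/\eta=1$ for $\eta=0$. The function $\rho$ is a probability density. We have $w=(v-V)\rho$, where $V(c)=\sin\gamma\,\sinh 2c/(\cosh2c+\cos\eta)$ is increasing. The $\rho$-measure of $\{V\le u\}$ equals $\mathsf d(u)$, and therefore
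\begin{equation}\label{eq:Hw}
\mathcal H(v)=\int_\RR w_+(c)\,dc .
\end{equation}

\begin{theorem}\label{thm:strings}
Restrict the state at time $t$ to $(-\infty,\lfloor vt\rfloor]$, and make all other sites empty. Let $n_s^t$ be the expected counting measure of the centers of strings of type $s$ in this state. Then, weakly as $t\to\infty$,
\begin{equation*}
\frac1t\sum_s d_s\,n^t_s\to w_+(c)\,dc .
\end{equation*}
In the rational case each of $n^t_{s_\pm}/t$ converges to $w_+(c)\,dc/P$. For every other fixed type, and for every fixed type in the irrational case, $n^t_s/t\to0$.
\end{theorem}

Both theorems are laws of large numbers. We do not obtain fluctuations or convergence of the spin at a single site.

\subsection{Method and related work}

We work with the commuting row operators that stand behind the Cauchy identities, and do not analyze the determinantal formulas themselves.

Theorem \ref{thm:spectrum} shows that the joint spectrum of the row operators consists of the strings of Takahashi and Suzuki \cite{TS}. These strings were related to normalizability in \cite{FZ,Hid}. Plancherel formulas for the infinite chain appear in \cite{BG,BCPS}. We give an independent proof of the statement we need, which involves all the row operators and includes roots of unity.

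The lower bound on $\hh$ uses the quasilocal charges of \cite{Pro,PI,IMP}, and a version of the string--charge duality of \cite{IQDB,DCD}. We prove that these charges are asymptotically additive over adjacent intervals in \emph{every} state. Since the numbers of strings on both sides of a cut are nonnegative, the conservation laws force at least $t\mathcal H(v)-o(t)$ particles, on average, to lie to the left of $vt$.

For the upper bound, note that a row of vertices can carry only a bounded number of particles across a given edge. We approximate the evolution of the domain wall by a polynomial in the row operators whose total capacity is $t\mathcal H(v)+o(t)$. Rare strings are handled by low degree approximations of threshold functions, a device from complexity theory \cite{NS}. Polynomials are used in a related way to bound entanglement in \cite{AKLV}.

\subsection{Notation}

We write $\hat f(\kappa)=\int f(c)e^{-i\kappa c}dc$. By $C_0$ we denote the continuous functions on $\RR$ vanishing at infinity. For $|b|<\pi$ put
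\begin{equation}\label{eq:theta}
\vartheta_b(c)=2\arctan\bigl(\tanh c\,\tan\tfrac b2\bigr),\quad
e^{i\vartheta_b(c)}=\frac{\cosh(c+ib/2)}{\cosh(c-ib/2)},\quad
\widehat{\vartheta_b'}(\kappa)=2\pi\frac{\sinh(b\kappa/2)}{\sinh(\pi\kappa/2)}.
\end{equation}
In the rational case $\rho=\vartheta_\eta'/(2\eta)$. A prime on an operator is the derivative in the spectral parameter $\lambda$. All constants may depend on $\gamma$ and $v$.

\subsection{Organization of the paper}

Section \ref{sec:vertex} introduces the row operators, and Section \ref{sec:spectrum} describes their spectrum. In Section \ref{sec:charges} we study the conserved charges. The lower bound is proved in Section \ref{sec:lower}. In Section \ref{sec:upper} we prove the upper bound and deduce both theorems.

\section{Vertex weights and row operators}\label{sec:vertex}

\subsection{Definition of vertex weights}

Let $\mathbb V$ have the orthonormal basis $|k\rangle$, $k\ge0$, where $k$ counts the particles on a horizontal edge. A site has the basis $|0\rangle,|1\rangle$. The operator $L=L(\lambda,\delta)$ on $\mathbb V\otimes\CC^2$ fixes $|0,0\rangle$. For $k\ge1$ it acts in the basis $|k,0\rangle,|k-1,1\rangle$ by
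\begin{equation}\label{eq:L}
\frac1{\cosh(\lambda+\frac{i\delta}2)}
\begin{pmatrix}\cosh(\lambda+\frac{i\delta}2-ik\gamma)&\beta_k\\ \beta_k&\cosh(\lambda-\frac{i\delta}2+ik\gamma)\end{pmatrix},
\quad \beta_k^2=-\sin(k\gamma)\sin(k\gamma-\delta).
\end{equation}
Changing the signs of the $\beta_k$ conjugates $L$ by a diagonal matrix in $\mathbb V$. If $\beta_D=0$, we restrict $\mathbb V$ to $0\le k<D$.

These are the higher spin six vertex weights with horizontal spin $\frac12(\delta/\gamma-1)$. They satisfy the Yang--Baxter equation with the six vertex weights $\sinh(u+i\gamma)$, $\sinh u$, $i\sin\gamma$; see \cite{KBI}. Its derivative at $u=0$ is Sutherland's relation \cite{Sut}
\begin{equation}\label{eq:Suth}
[\mathsf h_x,L_{x+1}L_x]=\tfrac i2\sin\gamma\,\bigl(L_{x+1}L_x'-L_{x+1}'L_x\bigr).
\end{equation}
For an interval $I=[a,b]$ we put $U_I=L_b\cdots L_a$.

\subsection{Row operators and spin Hall--Littlewood functions}

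Fix the number of particles $N$. For configurations $\vec x=(x_1<\dots<x_N)$ and $\vec y$, define the \emph{row operator} $T=T(\lambda,\delta)$ by $T(\vec x,\vec y)=\langle0,\vec x|U_I|0,\vec y\rangle$, where $I$ contains both configurations. It moves particles to the right: $T(\vec x,\vec y)=0$ unless $y_j\le x_j$ for all $j$.

For \emph{roots} $\mu_1,\dots,\mu_N\in\CC/i\pi\ZZ$ put
\begin{equation*}
\zeta_j=\frac{\sinh(\mu_j-i\gamma/2)}{\sinh(\mu_j+i\gamma/2)},\qquad
\mathsf c_{jk}=\frac{\sinh(\mu_j-\mu_k-i\gamma)}{\sinh(\mu_j-\mu_k)}=\frac{1+\zeta_j\zeta_k-2\Delta\zeta_j}{\zeta_k-\zeta_j},
\end{equation*}
and
\begin{equation}\label{eq:Psi}
\Psi_{\vec x}(\mu)=\sum_{\sigma\in S_N}\sigma\Bigl(\prod_{j<k}\mathsf c_{jk}\prod_j\zeta_j^{x_j}\Bigr),\qquad
Q_\mu(y)=\prod_{j=1}^N\cosh\bigl(y-\mu_j-\tfrac{i\gamma}2\bigr),
\end{equation}
where $\sigma$ permutes the roots. Up to a factor independent of $\vec x$, $\Psi_{\vec x}$ is the spin Hall--Littlewood function with $q=e^{2i\gamma}$, spin parameter $-q^{-1/2}$, and variables $-e^{-2\mu_j}$. It is a symmetric Laurent polynomial in the $\zeta_j$.

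We use the standard eigenrelation of the algebraic Bethe Ansatz \cite[Ch.~VII]{KBI}, which is the fused Pieri rule of \cite{Bor,BP}. If all $|\zeta_j|$ are sufficiently large, then
\begin{equation}\label{eq:eigen}
\sum_{\vec y}T(\vec x,\vec y)\Psi_{\vec y}(\mu)
=\frac{Q_\mu(\lambda-\frac{i\delta}2+i\gamma)}{Q_\mu(\lambda+\frac{i\delta}2)}\,\Psi_{\vec x}(\mu).
\end{equation}
Indeed, $\Psi$ is created by $N$ rows of spin $\frac12$, each bringing one particle from the far left. Moving $U_I$ through one of them by the Yang--Baxter equation gives one factor of the eigenvalue. In the remaining terms at most $N-1$ of these rows are occupied far to the left. For large $|\zeta_j|$ these terms are negligible as $I\uparrow\ZZ$.

\begin{lemma}\label{lem:identity}
Let $f(\vec y)$ be a finite linear combination of rows of products of the matrices $T(\lambda,\delta)$. If $\sum_{\vec y}f(\vec y)\Psi_{\vec y}=0$ for all large $|\zeta_j|$, then $f=0$. In particular, the row operators commute and satisfy every polynomial identity satisfied by their eigenvalues.
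\end{lemma}
\begin{proof}
The coordinates $y_j$ are bounded above on the support of $f$. The top homogeneous component of $\Psi_{\vec y}\prod_{j<k}(\zeta_k-\zeta_j)$ is $(\zeta_1\cdots\zeta_N)^{N-1}\det[\zeta_j^{y_k}]$. These determinants are linearly independent. So the finitely many $\vec y$ in the support with maximal $\sum y_j$ cannot cancel.
\end{proof}

\subsection{Admissible types}\label{sub:types}

For a pair of integers $s=(d,a)$ with $d\ge1$, put
\begin{equation*}
\delta_s=d\gamma-a\pi,\qquad \alpha^s_j\equiv\delta_s-2j\gamma\pmod{2\pi},\qquad \alpha^s_j\in(-\pi,\pi].
\end{equation*}
Note that $\alpha^s_{d-j}\equiv-\alpha^s_j$. We call the $\alpha_j^s$ with $0<j<d$ the \emph{inner angles}. Let $\omega_s$ be their smallest absolute value, and write $d_s=d$.

\begin{definition}
The pair $s$ is \emph{admissible} if $|\delta_s|<\pi$ and all inner angles satisfy $|\alpha_j^s|>|\delta_s|$. The second condition is equivalent to $\sin(j\gamma)\sin(j\gamma-\delta_s)>0$ for $0<j<d$. A \emph{type} is an admissible pair with $\delta_s\ne0$.
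\end{definition}

In the rational case let $s_\pm$ be the two pairs with $\delta_{s_\pm}=\pm\eta$ and lengths $0<d_\pm<P$. Then $d_++d_-=P$. We call them the \emph{last} types. All other types, and all types in the irrational case, are called \emph{ordinary}.

\begin{lemma}\label{lem:types}
In the irrational case there are infinitely many types, and $\delta_s\to0$ as $d_s\to\infty$. In the rational case all types have $d_s<P$, and ordinary types have $|\delta_s|\ge2\eta$. The pairs $s_\pm$ are admissible, and the angles $\alpha_j^{s_\pm}$, $0\le j<d_\pm$, together run once over the odd multiples of $\eta$ modulo $2\pi$.

In both cases, for every ordinary type $s$ there is an admissible pair $p$ with $\omega_p=|\delta_s|$, and no other type $s'$ has $|\delta_{s'}|=|\delta_s|$.
\end{lemma}
\begin{proof}
Split the pairs into four classes by the parities of $d$ and $a$. In a given class consider the distances from $d'\gamma-a\pi$ to $2\pi\ZZ$, as $d'\ge0$ increases with fixed parity. The absolute values of the inner angles of $(d,a)$ are the terms with $d'<d$. So the admissible pairs are the strict record minima of this sequence, and $\omega$ is the preceding record. The class with $d,a$ even starts from $0$ and has no admissible pairs.

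In the irrational case the other three sequences have infimum $0$, which is not attained. Also, $\delta_s=\pm\delta_{s'}$ forces $s=s'$.

In the rational case each sequence runs over the even or over the odd multiples of $\eta$. The class of $(P,P\gamma/\pi)$ has final record $0$. The two remaining classes have final record $\eta$, attained at $s_\pm$. A pair with $d>P$ has $\alpha_0$ among its inner angles, and an admissible pair with $d=P$ has $\delta=0$. Hence types have $d<P$, and $\delta_s=\delta_{s'}$ forces $s=s'$. If $\delta_s=-\delta_{s'}$, then $d_s+d_{s'}=P$ and $\alpha_j^{s'}=\alpha^s_{d_s+j}$. The angles of $s$ and $s'$ then fill a whole coset of $2\eta\ZZ$, and admissibility gives $|\delta_s|=\eta$.
\end{proof}

\subsection{Bounded and unitary row operators}

Suppose that the upper left entry of \eqref{eq:L} has modulus less than $1$ for all $1\le k\le N$ allowed in $\mathbb V$. Then $T(\vec x,\vec y)$ decays exponentially in $|\vec x-\vec y|$. So $T$ is bounded on $\ell^2$, and is analytic in its parameters in the operator norm.

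If in addition $L$ is unitary, then so is $T$. Indeed, beyond the last particle the row empties at an exponential rate, so $T$ is an isometry. The same holds for $T^*$, which is a row running from right to left.

The block \eqref{eq:L} is unitary with nonzero off-diagonal entries when $\lambda,\delta$ are real, $|\delta|<\pi$, and $\beta_k^2<0$. We use the following two families.
\begin{enumerate}
\item[(T1)] $T_p(\lambda):=T(\lambda,\delta_p)$, where $p$ is admissible, $d_p\ge2$, and $\lambda$ is near the real axis. Here $\dim\mathbb V=d_p$, and $T_p(\lambda)$ is unitary for real $\lambda$.
\item[(T2)] In the irrational case, $T(\lambda,\delta)$ with real $\lambda$ and real $\delta$ small in terms of $N$. These operators are unitary. In the rational case, $T(\lambda,\delta)$ with $|\operatorname{Im}(\lambda+i\delta/2)|<\eta/2$. Here $\dim\mathbb V\le P$, and the operator is unitary for real $\lambda,\delta$ with $|\delta|<\eta$.
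\end{enumerate}
The pair $p_0=(2,1)$ gives the six vertex transfer matrix $T_0:=T_{p_0}$. As usual,
\begin{equation}\label{eq:SH}
T_0(0)=(-1)^N\mathsf S,\qquad H=\tfrac i2\sin\gamma\;T_0(0)^*\,T_0'(0),
\end{equation}
where $\mathsf S$ shifts all particles one step to the right.

Let $\cA_r$ be the space of bounded operators whose matrix elements vanish whenever $\hh(0)$ increases by more than $r$. This space is weakly closed, and
\begin{equation}\label{eq:range}
\cA_r\cA_{r'}\subset\cA_{r+r'},\qquad T\in\cA_0,\qquad T^*\in\cA_{\dim\mathbb V-1}.
\end{equation}

\subsection{Reduction to finite systems}\label{sub:finite}

We use the Lieb--Robinson bound \cite{LR} in the following form. Let an observable $O$ be supported on a finite set $A$. Deleting terms of $H$ at distance at least $m$ from $A$ changes $e^{itH}Oe^{-itH}$ by at most $C|A|\,\|O\|e^{C|t|-m}$.

The empty and the fully packed states are stationary. So a spin at distance $m$ from the wall is flipped at time $t$ with probability at most $Ce^{Ct-m}$. Put $\ell=\lceil C_1t\rceil$ with $C_1$ large. Up to errors $O(e^{-t})$, we may study $\hh(x)$, $x=vt+O(1)$, in either of two systems:
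\begin{itemize}
\item the open chain $\Lambda=(-\ell,\ell]$ started from the domain wall;
\item the infinite chain started from the \emph{block} $\psi_N$ of $N=\ell$ particles at $1,\dots,N$.
\end{itemize}
In the first system, at any time up to $t$, all spins outside $(-\ell/2,\ell/2]$ have their initial values with probability $1-O(e^{-t})$.

\section{Joint spectrum of the row operators}\label{sec:spectrum}

\subsection{Formulation of the result}

A \emph{string} of type $s$ with center $c\in\RR$ is the collection of roots $c+\frac i2(\pi-\gamma+\alpha_j^s)$, $0\le j<d_s$. The corresponding zeros of $Q_\mu$ are $c+i\alpha^s_j/2$.

We also allow roots $\pm\infty$, which contribute factors $e^{\mp y}$ to $Q_\mu$. Multisets of $N$ roots then correspond bijectively to lines in the space $\mathcal P$ spanned by $e^{(N-2k)y}$, $0\le k\le N$.

The unitary operators in (T1) and (T2) generate a commutative $C^*$-algebra, by Lemma \ref{lem:identity}. By analyticity it contains the other operators of these families.

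\begin{theorem}\label{thm:spectrum}
For almost every character $\chi$ of this algebra, with respect to its spectral measure, there is a multiset $\mu$ of $N$ roots such that $\chi(T(\lambda,\delta))$ is the eigenvalue in \eqref{eq:eigen}. The finite roots of $\mu$ form a union of strings.
\end{theorem}

The proof takes five steps. In Steps 2--4 we assume the irrational case.

\subsection{Step 1. Roots of a character}

We look for $0\ne Q\in\mathcal P$ such that
\begin{equation}\label{eq:TQ}
\chi(T(\lambda,\delta))\,Q(\lambda+\tfrac{i\delta}2)=Q(\lambda-\tfrac{i\delta}2+i\gamma).
\end{equation}

In the irrational case, consider the equations for $T_0(\lambda)$, $\lambda\in\mathbb Q$, as a linear system for $Q$. Its minors of size $N+1$ vanish by Lemma \ref{lem:identity}. The ratio of two solutions has periods $i\pi$ and $i\gamma$, so it is constant. Thus the rank is $N$. Cramer's rule gives an element $\mathbf Q$ of $\mathcal P$ whose coefficients are polynomials in the $T_0(\lambda)$, such that $\chi(\mathbf Q)\ne0$ and $\mathbf Q$ acts on each $\Psi(\mu)$ as a multiple of $Q_\mu$. Countably many such $\mathbf Q$ serve all characters. By Lemma \ref{lem:identity}, $Q=\chi(\mathbf Q)$ satisfies all the equations \eqref{eq:TQ}.

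In the rational case, let $\mathbf Q(y)$ be the operator in (T2) with eigenvalue $Q_\mu(y)/Q_\mu(0)$. By Lemma \ref{lem:identity}, $Q=\chi(\mathbf Q)$ belongs to $\mathcal P$ and satisfies \eqref{eq:TQ}. Moreover $Q(0)=1$. Taking the argument in the right-hand side of \eqref{eq:TQ} to be $0$, we get
\begin{equation}\label{eq:gap}
Q(y)\ne0\quad\text{for }|\operatorname{Im}y|<\eta/2 .
\end{equation}
In both cases we define $\mu$ by $Q\propto Q_\mu$.

\subsection{Step 2. Singular roots}

We claim that almost surely no root equals $\pm i\gamma/2$, so that all $\zeta_j$ are finite and nonzero.

The boost operator $\mathsf B=\sum_xx\,\mathsf h_x$ \cite{Tet} is a band matrix with linearly growing entries. It is therefore essentially self-adjoint on finitely supported vectors. The operator $T_0(\lambda)$ maps these vectors to exponentially decaying ones, and \eqref{eq:Suth} gives $[\mathsf B,T_0]=\frac i2\sin\gamma\,T_0'$. Hence conjugation by the unitary group of $\mathsf B$ translates $\lambda$.

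It follows that translating all roots by a real number preserves null sets. Each $\mu$ lies in only finitely many translates of the set where some root is $\pm i\gamma/2$. So one of these uncountably many translates is null, and then all of them are.

\subsection{Step 3. Polynomial growth}

Let $E$ be the spectral measure and $\nu=\sum_{\vec x}(1+|\vec x|)^{-N-1}E_{\vec x\vec x}$. The densities $G_\chi(\vec x,\vec y)=dE_{\vec x\vec y}/d\nu$ form, almost surely, a nonzero positive semidefinite kernel of polynomial growth.

The function $\Psi_{\vec x}(\mu)$ is a symmetric Laurent polynomial in the $\zeta_j$. Multiplying it by a large power of $\prod_j\sinh(\mu_j+\frac{i\gamma}2)\sinh(\mu_j-\frac{i\gamma}2)$ gives a homogeneous polynomial $\tilde\Psi_{\vec x}(Q_\mu)$ in the coefficients of $Q_\mu$. Use the same power for $\vec x$ and $\vec x'$. By Lemma \ref{lem:identity}, row $\vec x$ of $\tilde\Psi_{\vec x'}(\mathbf Q)$ equals row $\vec x'$ of $\tilde\Psi_{\vec x}(\mathbf Q)$. Together with Step 2 this gives, almost surely,
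\begin{equation*}
\Psi_{\vec x'}(\mu)\,G_\chi(\vec x,\vec y)=\Psi_{\vec x}(\mu)\,G_\chi(\vec x',\vec y).
\end{equation*}
Choose $\vec x',\vec y$ with $G_\chi(\vec x',\vec y)\ne0$. We see that $\Psi_{\vec x}(\mu)$ grows at most polynomially in $\vec x$.

\subsection{Step 4. Polynomial growth implies strings}

Consider the functional
\begin{equation*}
\mathcal S(f)=\sum_\sigma\sigma\Bigl(f\prod_{j<k}\mathsf c_{jk}\Bigr)\Big|_\mu
\end{equation*}
on holomorphic germs, defined by continuity if some roots coincide. It is a sum of distributions of finite order supported at the orderings of $\mu$. So $\Psi_{\vec x}(\mu)$ is a sum of distinct exponentials $\prod_j\zeta_j^{x_j}$ with nonzero polynomial coefficients, one for each ordering in the support of $\mathcal S$. Each exponential can be isolated by a difference operator. Hence each has polynomial growth on a translate of the cone $x_1<\dots<x_N$. This means that for every ordering in the support,
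\begin{equation}\label{eq:temp}
|\zeta_1\cdots\zeta_N|=1,\qquad|\zeta_k\cdots\zeta_N|\le1\quad\text{for all }k.
\end{equation}

\begin{lemma}\label{lem:support}
Let $\mu_*$ be finite, and let $m_j$ be the multiplicity of $\mu_*+ij\gamma$ in $\mu$. Suppose that $m_j\ge h>m_{b+1}$ for $a\le j\le b$. Then the last $b-a+1$ entries of some ordering in the support of $\mathcal S$ form the set $\{\mu_*+ij\gamma\colon a\le j\le b\}$.
\end{lemma}
\begin{proof}
Let $f$ be a symmetric germ in the last $b-a+1$ variables, supported at this set. The symmetrization of $\prod\mathsf c_{jk}$ in $n$ variables is $\prod_{k\le n}\frac{\sin k\gamma}{\sin\gamma}\ne0$. So, up to a nonzero constant,
\begin{equation*}
\mathcal S(f)=\sum_{|J|=b-a+1}f(\mu_J)\prod_{j\notin J,\,k\in J}\mathsf c_{jk}.
\end{equation*}
Perturb the roots at $\mu_*+ij\gamma$ by small distinct numbers, and let $p_j$ be the monic polynomial of degree $m_j$ with these numbers as zeros. A subset $J$ that contributes selects one zero $y_j$ of $p_j$ for each $a\le j\le b$. Its term equals
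\begin{equation*}
f\cdot g\cdot\frac{p_{b+1}(y_b)}{\prod_{j=a}^bp_j'(y_j)}\prod_{j=a}^{b-1}\frac{p_{j+1}(y_j)-p_{j+1}(y_{j+1})}{y_j-y_{j+1}},
\end{equation*}
where $g$ is a nonvanishing holomorphic function of the $y_j$ and of the coefficients of the $p_j$. Write the sum as a contour integral and let $p_j(y)\to y^{m_j}$. The result is the coefficient of $\prod_jy_j^{m_j-1}$ in $fg\Pi$, where
\begin{equation*}
\Pi=y_b^{m_{b+1}}\prod_{j=a}^{b-1}\frac{y_j^{m_{j+1}}-y_{j+1}^{m_{j+1}}}{y_j-y_{j+1}} .
\end{equation*}
The polynomial $\Pi$ has nonnegative coefficients. Choosing $y_j^{h-1}y_{j+1}^{m_{j+1}-h}$ in its $j$-th factor gives a monomial that divides $\prod_jy_j^{m_j-1}$. Since $fg$ is an arbitrary germ, we can make $\mathcal S(f)\ne0$.
\end{proof}

Split the finite roots into \emph{chains}: in each coset $\mu_*+i\gamma\ZZ$, take the connected components $[a,b]$ of the sets $\{j\colon m_j\ge h\}$, $h\ge1$. By Lemma \ref{lem:support} and \eqref{eq:temp},
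\begin{equation}\label{eq:chain}
\bigl|\sinh\bigl(\mu_*+i(a'-\tfrac12)\gamma\bigr)\bigr|\le\bigl|\sinh\bigl(\mu_*+i(b+\tfrac12)\gamma\bigr)\bigr|,\qquad a\le a'\le b.
\end{equation}
Infinite roots have $|\zeta|=1$, and $|\zeta_1\cdots\zeta_N|=1$. Therefore equality holds at $a'=a$ for every chain.

Write $\mu_*+i(b+\frac12)\gamma=c+i(\pi+\delta)/2$ with $c\in\RR$ and $|\delta|\le\pi$, and let $d=b-a+1$. Then \eqref{eq:chain} says that $\cos(\delta-2j\gamma)\le\cos\delta$ for $1\le j\le d$, with equality at $j=d$. As $\gamma/\pi$ is irrational, the equality gives $\delta\in d\gamma+\pi\ZZ$, and the other inequalities are strict. So the chain is a string. This proves Theorem \ref{thm:spectrum} in the irrational case.

\subsection{Step 5. The rational case}

The operator $T_0(\lambda)$ is norm continuous in $\gamma$. For any $\lambda_1,\dots,\lambda_m\in\RR$, the operator $\sum_j|T_0(\lambda_j)-\chi(T_0(\lambda_j))|^2$ has $0$ in its spectrum. So, on a dense set of $\lambda$, the function $\chi(T_0(\lambda))$ is a limit of eigenvalues of string configurations for some $\gamma_n\to\gamma$ with $\gamma_n/\pi$ irrational. Pass to a subsequence along which the pairs $(d,a)$ are constant and the centers converge in $[-\infty,\infty]$. The product in \eqref{eq:eigen} telescopes along a string, and we get
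\begin{equation}\label{eq:T0}
\chi(T_0(\lambda))=\mathrm{const}\cdot\prod_{(s,c)}e^{i\vartheta_{\delta_s}(c-\lambda)}.
\end{equation}
The limiting pairs satisfy the admissibility inequalities weakly. If $d<P$, the angles $\alpha_0,\dots,\alpha_d$ are distinct, so the pair is a type. If $d\ge P$, the angles fill a coset of $2\eta\ZZ$, so $\delta_s\in\{0,\pm\eta\}$. We delete such a pair or replace it by $s_\pm$. We also delete pairs of strings of types $s_+,s_-$ with a common center. None of this changes \eqref{eq:T0}.

Let $Q_0$ correspond to the remaining strings. By \eqref{eq:TQ}, the divisor of $Q/Q_0$ is invariant under the shift by $i\gamma$, and hence by $i\eta$. Every orbit $y+i\eta\ZZ$ either meets the strip \eqref{eq:gap} or contains two points $c\pm i\eta/2$ with $c$ real. By Lemma \ref{lem:types} and our deletions, $Q_0$ does not vanish on a whole orbit. So $Q/Q_0$ has no poles. By \eqref{eq:gap}, each orbit of its zeros is a pair of last strings with a common center. This completes the proof of Theorem \ref{thm:spectrum}.

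\section{Conserved charges}\label{sec:charges}

From now on we identify the commuting operators with functions of the roots.

\subsection{Counting strings}

For real $\lambda$ define
\begin{equation*}
X_p(\lambda)=iT_p(\lambda)^*T_p'(\lambda),\qquad Z(\lambda)=-2i\,T(\lambda,0)^*\,\partial_\delta T(\lambda,\delta)\big|_{\delta=0}.
\end{equation*}
By telescoping in \eqref{eq:eigen}, a string $(s,c)$ contributes to $T_p(\lambda)$ the factor
\begin{equation*}
\pm\prod_{j=1}^{d_p-1}\frac{\sinh(\lambda-c+\frac i2(\alpha^p_j-\delta_s))}{\sinh(\lambda-c-\frac i2(\alpha^p_j-\delta_s))}
=\pm\prod_je^{i\vartheta_{b_j}(c-\lambda)}.
\end{equation*}
Here $b_j\equiv\pi-\alpha_j^p+\delta_s\pmod{2\pi}$ with $|b_j|<\pi$, and the index $j$ is omitted on the right if $\alpha_j^p=\delta_s$. Thus
\begin{equation*}
X_p(\lambda)=\sum_{(s,c)}K_{p,s}(c-\lambda),\qquad K_{p,s}=\sum_j\vartheta'_{b_j}.
\end{equation*}
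In particular, $K_{p_0,s}=\vartheta'_{\delta_s}$. For fixed $p$, the even functions $K_{p,s}$ form a bounded set in the Schwartz space, by Lemma \ref{lem:types}. Put
\begin{equation*}
C_p(\kappa)=\sum_{j=1}^{d_p-1}\cosh\bigl((\pi-|\alpha_j^p|)\kappa/2\bigr).
\end{equation*}
From \eqref{eq:theta} and the symmetry of the inner angles,
\begin{equation}\label{eq:KC}
\hat K_{p,s}-C_p\,\widehat{\vartheta'_{\delta_s}}=
\begin{cases}0,&|\delta_s|<\omega_p,\\-2\pi\sgn\delta_s,&|\delta_s|=\omega_p.\end{cases}
\end{equation}
The second line accounts for the omitted index.

Similarly, $Z(\lambda)=\sum_j\sum_\pm\tanh(\mu_j-\lambda\pm i\gamma/2)$. Hence
\begin{equation}\label{eq:Y}
-Z'(\lambda)=\sum_{(s,c)}Y_s(c-\lambda),\qquad
\hat Y_s(\kappa)=\frac{2\pi\kappa}{\sinh(\pi\kappa/2)}\sum_{j=0}^{d_s-1}\cosh\bigl((\pi-|\alpha_j^s|)\kappa/2\bigr).
\end{equation}
Infinite roots contribute neither to $X_p$ nor to $Z'$.

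Let $\mathsf N_s(g)$ be the sum of $g(c)$ over the strings of type $s$. Let $\mathcal G$ be the space of functions $g$ with $\hat g\in C_c^\infty$.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item Let $g\in\mathcal G$ and let $s$ be ordinary. There are $f_p\in\mathcal G$, with $p$ in a finite set depending only on $s$, such that $\sum_pf_p*K_{p,s'}=g\mathbf 1_{s'=s}$ for all types $s'$. Thus $\mathsf N_s(g)=\sum_p\int f_pX_p\,d\lambda$. In the rational case, $\mathsf N_{s_+}(g)-\mathsf N_{s_-}(g)$ has a representation of the same kind.
\item For every type $s$ there is $r_s$, independent of $N$, such that $\mathsf N_s(g)\in\cA_{r_s}$ for all bounded Borel functions $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the ordinary types by decreasing $|\delta_s|$ and use induction. Take $p$ with $\omega_p=|\delta_s|$. By \eqref{eq:KC} and Lemma \ref{lem:types}, the function $\hat K_{p,s'}-C_p\hat K_{p_0,s'}$ is a nonzero constant for $s'=s$, and vanishes for all other types except the finitely many earlier ones. Multiply it by a suitable multiple of $\hat g$, and remove the earlier types by the induction hypothesis.

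For the last types, use that $\hat K_{p_0,s_\pm}=\pm\widehat{\vartheta_\eta'}$ has no zeros. This proves the first claim. Since $\hat Y_{s_+}+\hat Y_{s_-}>0$, each of $\mathsf N_{s_\pm}(g)$ can be represented if we also allow $Z'$. In particular, the strings are uniquely and measurably determined by the character.

By \eqref{eq:range}, $X_p\in\cA_{d_p-1}$, and $Z'\in\cA_{P-1}$ in the rational case. This gives the second claim for $g\in\mathcal G$. It passes to bounded pointwise limits of $g$ because $\cA_r$ is weakly closed.
\end{proof}

\subsection{Additivity}

By a \emph{state} on a finite interval we mean a density matrix $\varrho$ that commutes with the number of particles. We extend it by empty sites, and denote by $\mathsf x_p(\varrho)$ and $\mathsf z(\varrho)$ the expectations of $X_p(\lambda)$ and $Z(\lambda)$. A tilde denotes the spin flip, which exchanges particles and holes in the interval. Put $\tau=\tanh\lambda$.

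\begin{proposition}\label{prop:add}
Fix $\lambda\in\RR$ and $p$. Let $\varrho$ be a state on $\Lambda=I\cup J$, where the interval $J$ follows $I$. Let $\varrho_I,\varrho_J$ be its restrictions. Uniformly in $\varrho$ and in the cut, as $|\Lambda|\to\infty$,
\begin{align*}
\mathsf x_p(\varrho)&=\mathsf x_p(\varrho_I)+\mathsf x_p(\tilde\varrho_J)+O(1),\\
\mathsf z(\varrho)&=\mathsf z(\varrho_I)-\mathsf z(\tilde\varrho_J)-2\tau|J|+o(|\Lambda|).
\end{align*}
Moreover, in the state $|0\rangle\langle0|\otimes\varrho$, the operator $iU_\Lambda^*U_\Lambda'$ at $\delta=\delta_p$ has expectation $\mathsf x_p(\varrho)+O(1)$. The operator $-2iU_\Lambda^*\partial_\delta U_\Lambda$ at $\delta=0$ has expectation $\mathsf z(\varrho)$, and $|\mathsf z(\varrho)|\le2|\Lambda|$.
\end{proposition}

In both parts of the proof we show that the charge of an interval hardly depends on the state in which the row enters it.

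\begin{proof}[Proof for $X_p$]
For an interval $J$ write $T_p=\Omega_+U_J\Omega_-$. Here $\Omega_-$ maps configurations to the left of $J$ to such configurations together with a vector of $\mathbb V$. The operator $\Omega_+$ maps a vector of $\mathbb V$ and a configuration to the right of $J$ to configurations there. Both are unitary, for the same reason as $T_p$. Their $\lambda$-derivatives are bounded on each sector with a fixed number of particles.

Let $\phi$ be a unit vector in $\mathbb V\otimes(\CC^2)^{\otimes J}$, extended by empty sites, and let $\xi=\Omega_-^*\phi$. Then $\xi$ has fewer than $d_p$ particles to the left of $J$ and none to the right. Its restriction to $J$ is that of $\phi$.

Expand $\langle\xi,T_p^*T_p'\xi\rangle$ and $\langle\xi,T_p'T_p^*\xi\rangle$ by the product rule. In every term containing $\Omega_\pm'$, this operator acts on fewer than $2d_p$ particles, so the term is $O(1)$. Since $\Omega_+^*\xi=|0\rangle\otimes\xi$, we get
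\begin{equation*}
\langle\xi,T_p^*T_p'\xi\rangle=\langle\phi,U_J^*U_J'\phi\rangle+O(1),\qquad
\langle\xi,T_p'T_p^*\xi\rangle=\bigl\langle\phi,(1\otimes\langle0|U_J'U_J^*|0\rangle)\phi\bigr\rangle+O(1).
\end{equation*}
The first relation identifies $\mathsf x_p$ with the expectation of $iU^*U'$ up to $O(1)$. The two left-hand sides are equal, because the row operators commute. So $U_J^*U_J'$ is within $O(1)$ in norm of an operator that acts trivially on $\mathbb V$. Additivity now follows from
\begin{equation*}
U_\Lambda^*U_\Lambda'=U_I^*U_I'+U_I^*(U_J^*U_J')U_I .
\end{equation*}
Finally, by \eqref{eq:L}, the spin flip combined with $k\mapsto d_p-1-k$ changes $L(\lambda,\delta_p)$ only by a sign and a diagonal conjugation in $\mathbb V$. Hence $\mathsf x_p(\tilde\varrho_J)=\mathsf x_p(\varrho_J)+O(1)$.
\end{proof}

\begin{proof}[Proof for $Z$]
Take $\beta_k=-i\sin k\gamma$ at $\delta=0$, and embed $\mathbb V$ into $\ell^2(\ZZ)$. Let $\mathsf k$ be multiplication by $k$, and $\Theta|k\rangle=|k+1\rangle$. Let $\mathsf K$ be $\mathsf k$ plus the occupation number of the site. Put
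\begin{equation*}
\mathsf n=\tau\sigma^3+\sech\lambda\,(\Theta\sigma^++\Theta^{-1}\sigma^-),
\end{equation*}
where $\sigma^+$ removes a particle from the site. Then $\mathsf n^2=1$. By \eqref{eq:L}, $L(\lambda,0)=e^{-i\gamma\mathsf K\mathsf n}$, and $-2iL^*\partial_\delta L$ is the compression of $\mathsf n-\tau$ to $\mathbb V\otimes\CC^2$. The expectation of $\mathsf n-\tau$ on an empty site is zero. So $\mathsf z(\varrho)+\tau|\Lambda|$ is the expectation of
\begin{equation*}
M_\Lambda=\sum_{x\in\Lambda}U_{<x}^*\,\mathsf n_x\,U_{<x}
\end{equation*}
in $|0\rangle\langle0|\otimes\varrho$, where $U_{<x}$ is the product over the sites of $\Lambda$ before $x$.

We have $L^*\Theta L=\Theta e^{i\gamma\mathsf n}$. Hence, in the spectral representation $\Theta=e^{i\varphi}$, the operator $M_J$ is multiplication by a matrix valued trigonometric polynomial, and
\begin{equation}\label{eq:rec}
M_{[a,b]}(\varphi)=\sum_\pm\frac{1\pm\mathsf n_a(\varphi)}2\otimes\bigl(M_{[a+1,b]}(\varphi\pm\gamma)\pm1\bigr).
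\end{equation}
This is a form of the vertex--face transformation \cite{Bax}. The spin flip sends $\mathsf n(\varphi)$ to $-\mathsf n(\pi-\varphi)$, and so sends $M_J(\varphi)$ to $-M_J(\pi-\varphi)$. Thus the constant term $\bar M_J$ is odd under the flip. It remains to replace $M_J$ by $\bar M_J$ in $M_\Lambda=M_I+U_I^*M_JU_I$.

We claim that
\begin{equation}\label{eq:mono}
M_J(\varphi)\le M_J(\varphi+2\gamma)+2 .
\end{equation}
Indeed, assume this for $M=M_{[a+1,b]}$. Then \eqref{eq:rec} gives
\begin{equation*}
M_{[a,b]}(\varphi)\le1\otimes\bigl(M(\varphi+\gamma)+1\bigr)\le M_{[a,b]}(\varphi+2\gamma)+2 .
\end{equation*}

\emph{Rational case.} The difference of the two sides of \eqref{eq:mono} is a nonnegative matrix function with mean $2$. Its Fourier coefficients have norm at most $2$. So the $m$-th Fourier coefficient of $M_J$ has norm at most $1/|\sin m\gamma|$. Only $|m|<P$ matters, since the row stays in $0\le k<P$. The replacement therefore costs $O(1)$.

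\emph{Irrational case.} Fix $\epsilon>0$. As $1/|\sin\theta|$ is not integrable, there is a real trigonometric polynomial $g$ with mean $1$ and $|g(\theta)\sin\theta|\le\epsilon$. Define $\Phi$ by $\Phi(k)-\Phi(k-1)=g(k\gamma)$. Then $\Phi(k)-k$ is bounded, and $\|[\Phi(\mathsf k),L]\|\le\epsilon$. Since $\epsilon$ is arbitrary, $\|[\mathsf k,U_J]\|=o(|J|)$. Consequently,
\begin{equation*}
\sup_\varphi\|\partial_\varphi M_J\|=\|[\mathsf k,M_J]\|=o(|J|^2).
\end{equation*}
By Dirichlet's theorem, for infinitely many $m$ the points $2k\gamma$, $0\le k<m$, are $4\pi/m$-dense in the circle. Take $|J|=Am$ with $A$ a large integer. By \eqref{eq:mono}, for all $\varphi,\varphi'$,
\begin{equation*}
M_J(\varphi)\le M_J(\varphi')+2m+o(A^2m)\qquad(m\to\infty).
\end{equation*}
So for every $\epsilon>0$ there is a length $l$ such that $\|M_J-\bar M_J\|\le\epsilon l$ when $|J|=l$. Cutting a longer interval into pieces of length $l$, we get $\|M_J-\bar M_J\|=o(|J|)$ in general.
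\end{proof}

\subsection{Limits of string densities}

Define the probability measure $\varsigma$ by $\hat\varsigma(\kappa)=(\eta\kappa/2)/\sinh(\eta\kappa/2)$. It is the point mass at $0$ in the irrational case. By \eqref{eq:theta},
\begin{equation}\label{eq:sigma}
\varsigma*\rho=\tfrac12\sech^2 .
\end{equation}
In the irrational case put $\mathsf y=0$. In the rational case put
\begin{equation*}
\mathsf y=\frac1{4\pi}\sum_\alpha\pm\bigl(\vartheta'_{\pi-\alpha+\eta}-\vartheta'_{\pi-\alpha-\eta}\bigr).
\end{equation*}
Here $\alpha=3\eta,5\eta,\dots,2\pi-3\eta$ runs over the inner angles of $s_\pm$, and the sign is that of the type to which $\alpha$ belongs. Formula \eqref{eq:Y} gives
\begin{equation}\label{eq:Ypm}
Y_{s_+}+Y_{s_-}=4P\varsigma,\qquad Y_{s_+}-Y_{s_-}=4P\varsigma*\mathsf y .
\end{equation}
We have $\vartheta_b'*\sgn=2\vartheta_b$, and $\vartheta_b(c)$ is monotone in $b$. The sum of absolute values therefore telescopes, and
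\begin{equation}\label{eq:ybound}
\|\mathsf y*\sgn\|_\infty\le\|\vartheta_{\pi-2\eta}\|_\infty/\pi=1-2/P<1 .
\end{equation}

\begin{lemma}\label{lem:limit}
Let $\varrho^t$ be states with $O(t)$ particles, and let $n_s^t$ be the expected counting measures of their string centers. Suppose that $n^t_s/t\to0$ vaguely for every ordinary $s$. Along a subsequence, define finite measures by the vague limits
\begin{align*}
&\nn=\lim\tfrac1t\textstyle\sum_sd_sn_s^t,&&\ee=0&&\text{(irrational case)},\\
&\nn=\lim\tfrac P{2t}(n^t_{s_+}+n^t_{s_-}),&&\ee=\lim\tfrac P{2t}(n^t_{s_+}-n^t_{s_-})&&\text{(rational case)}.
\end{align*}
Then $|\ee|\le\nn$, and $-t^{-1}\partial_\lambda\mathsf z(\varrho^t)\to4\varsigma*(\nn+\mathsf y*\ee)$ as distributions in $\lambda$.
\end{lemma}
\begin{proof}
Test \eqref{eq:Y} against $g\in C_c^\infty$. Each $g*Y_s$ is in $C_0$, so any finite set of ordinary types contributes nothing to the limit. The rational case now follows from \eqref{eq:Ypm}.

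In the irrational case, the inverse Fourier transform of $2\pi\kappa\,\hat g(\kappa)\cosh(b\kappa/2)/\sinh(\pi\kappa/2)$ is a continuous function of $b\in[0,\pi]$ with values in $C_0$. Its average over $b$ is $4g$. The angles $\alpha^s_j$ become equidistributed as $d_s\to\infty$. Hence $g*Y_s/d_s\to4g$ uniformly, which gives the claim.
\end{proof}

\begin{corollary}\label{cor:block}
In the block state $\psi_N$, the expected number of strings of any fixed ordinary type is $o(N)$. In the rational case, the expected number of last strings with $|c|>c_*$ is at most $N\int_{|c|>c_*}\rho+o(N)$.
\end{corollary}
\begin{proof}
Proposition \ref{prop:add} with $I=\varnothing$ gives $\mathsf x_p=O(1)$ and $\mathsf z=-2\tau N+o(N)$ for each $\lambda$. Both quantities are $O(N)$ uniformly in $\lambda$, so dominated convergence applies. Lemma \ref{lem:count} with nonnegative $g\in\mathcal G$ shows that the hypothesis of Lemma \ref{lem:limit} holds with $t=N$. It also shows that $\ee=0$. By \eqref{eq:sigma}, $\nn=\rho$.

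Thus the measures $N^{-1}\sum_sd_sn_s$, which have mass at most $1$, converge vaguely to a probability measure. So they are tight, and both claims follow.
\end{proof}

\section{Lower bound on the height function}\label{sec:lower}

In this section we use the open chain $\Lambda=(-\ell,\ell]$ of Section \ref{sub:finite}. Let $\varrho$ be its state at time $t$.

\subsection{Conservation laws}

\begin{lemma}\label{lem:cons}
For fixed $\lambda$ and $p$,
\begin{equation*}
\mathsf x_p(\varrho)=O(1),\qquad\mathsf z(\varrho)=-2\ell\tanh\lambda-t\sin\gamma\,\sech^2\lambda+o(1).
\end{equation*}
\end{lemma}
\begin{proof}
At time $0$ we have $\mathsf x_p=O(1)$ by Proposition \ref{prop:add}. Also $\mathsf z=-2\ell\tau$, because $\mathsf n-\tau$ has expectation $-2\tau$ on an occupied site.

Let $U=U_\Lambda$. Let $A=L^{-1}L'$ at the first site and $\bar A=L'L^{-1}$ at the last site. Summing \eqref{eq:Suth} gives $U^{-1}HU=H+\frac i2\sin\gamma\,(A-U^{-1}\bar AU)$. Apply $\partial=\partial_\lambda$ or $\partial_\delta$, and put $\Xi=U^{-1}\partial U$. We get
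\begin{equation*}
[H,\Xi]=\tfrac i2\sin\gamma\,\Bigl(\partial A+[\Xi,A]-U_{<\ell}^{-1}\,(L_\ell^{-1}\partial L_\ell)'\,U_{<\ell}\Bigr).
\end{equation*}
Take the expectation at any time up to $t$, with the row entering empty. Up to exponentially small errors, the first site is empty and the last $\ell/2$ sites are occupied. The operators $A$ and $\partial A$ annihilate $|0,0\rangle$ on both sides, so the first two terms are negligible.

For $X_p$, the row reaches the last site in the state $d_p-1$, up to an exponentially small error. The weight of $|d_p-1,1\rangle$ is the constant $\pm1$. So the third term is negligible too.

For $Z$, the operator $(\mathsf n-\tau)'$ has expectation $-2\sech^2\lambda$ on an occupied site, whatever the state of the row. Hence the time derivative of $\mathsf z$, which is the expectation of $i[H,-2i\Xi]$, equals $-\sin\gamma\sech^2\lambda$ up to an exponentially small error.
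\end{proof}

\subsection{Proof of the lower bound}

Let $x=\lfloor vt\rfloor$, $I=(-\ell,x]$, and $J=(x,\ell]$. Proposition \ref{prop:add} and Lemma \ref{lem:cons} give, for each $\lambda$,
\begin{align}
\mathsf x_p(\varrho_I)+\mathsf x_p(\tilde\varrho_J)&=O(1),\label{eq:even}\\
\mathsf z(\varrho_I)-\mathsf z(\tilde\varrho_J)&=-2x\tanh\lambda-t\sin\gamma\,\sech^2\lambda+o(t).\label{eq:odd}
\end{align}
All terms are $O(t)$ uniformly in $\lambda$. By \eqref{eq:even} and Lemma \ref{lem:count}, for ordinary $s$ and $g\in\mathcal G$, the expectations of $\mathsf N_s(g)$ in $\varrho_I$ and $\tilde\varrho_J$ add up to $o(t)$. For $g\ge0$ both are nonnegative, so each is $o(t)$.

Thus Lemma \ref{lem:limit} applies to both states. Along a subsequence, let $(\nn,\ee)$ and $(\tilde\nn,\tilde\ee)$ be the limits. Applying \eqref{eq:even} to $\mathsf N_{s_+}-\mathsf N_{s_-}$ gives $\tilde\ee=-\ee$. Now differentiate \eqref{eq:odd}, use \eqref{eq:rho} and \eqref{eq:sigma}, and cancel $\hat\varsigma$. This yields
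\begin{equation}\label{eq:balance}
\nn-\tilde\nn+2\,\mathsf y*\ee=w .
\end{equation}

The interval $I$ contains $\hh(x)$ particles, and $J$ contains $\hh(x)-x$ holes. In the rational case the vague limit of $t^{-1}\sum_sd_sn_s^t$ is $\nn+P^{-1}(d_+-d_-)\ee$, and the terms with $\ee$ and $\tilde\ee$ cancel. So in both cases, along our subsequence,
\begin{equation*}
\liminf\frac{2\,\mathbb E_t\hh(x)-x}t\ge\nn(\RR)+\tilde\nn(\RR).
\end{equation*}
Put $\mathfrak D=\nn(\{w<0\})+\tilde\nn(\{w\ge0\})$. Then $|\ee|(\RR)\le\mathfrak D$. The function $w$ changes sign at most once. With the convention $\sgn0=1$, equation \eqref{eq:balance} gives
\begin{equation*}
\nn(\RR)+\tilde\nn(\RR)=\int\sgn w\;d(\nn-\tilde\nn)+2\mathfrak D\ge\int|w|+2\bigl(1-\|\mathsf y*\sgn\|_\infty\bigr)\mathfrak D .
\end{equation*}
Since $\int w=v$, we obtain the following from \eqref{eq:Hw} and \eqref{eq:ybound}.

\begin{proposition}\label{prop:lower}
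There is $c_\gamma>0$ such that, along every subsequence as above,
\begin{equation*}
\liminf\mathbb E_t\hh(x)/t\ge\mathcal H(v)+c_\gamma\mathfrak D .
\end{equation*}
In particular, $\liminf_{t\to\infty}\mathbb E_t\hh(x)/t\ge\mathcal H(v)$.
\end{proposition}

\section{Upper bound. Proof of Theorems \ref{thm:main} and \ref{thm:strings}}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For every $\epsilon>0$ we have $\mathbb P_t\bigl(\hh(\lfloor vt\rfloor)>t\mathcal H(v)+\epsilon t\bigr)\to0$.
\end{proposition}

We use the block $\psi_N$ with $N=\ell$, and we may take any integer $x=vt+O(1)$. The law of $\hh(x)$ at time $t$ is the law of $\hh(0)$ in the state $\mathcal U\psi_N$, where
\begin{equation*}
\mathcal U=\mathsf S^{-x}e^{-itH}.
\end{equation*}
In the state $\psi_N$ we have $\hh(0)=0$. So it suffices to approximate $\mathcal U\psi_N$ by vectors in $\cA_r\psi_N$, with $r/t$ close to $\mathcal H(v)$.

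The eigenvalues of $\mathcal U$ and $T_p(\lambda)$ are products over the roots. We multiply these operators by constant phases, so that a root at $-\infty$ contributes $1$. Then a root at $+\infty$ contributes $e^{-2i\gamma x}$ to $\mathcal U$ and $e^{2i\gamma(d_p-1)}$ to $T_p(\lambda)$. By \eqref{eq:SH}, a string $(s,c)$ contributes, respectively,
\begin{equation}\label{eq:phases}
\exp\Bigl(-i\int_{-\infty}^c\bigl(x\,\vartheta'_{\delta_s}+\tfrac t2\sin\gamma\,\vartheta''_{\delta_s}\bigr)\Bigr)
\qquad\text{and}\qquad
\exp\Bigl(i\int_{-\infty}^{c-\lambda}K_{p,s}\Bigr).
\end{equation}

\subsection{Polynomial approximation}

The next lemma lets us make a small error in the phase of every string, and an arbitrary error in the phases of rare strings.

\begin{lemma}\label{lem:poly}
Fix $r_0$ and a small $\theta>0$. Let $\mathcal E$ be a Borel set of pairs $(s,c)$, involving finitely many types, all with $r_s\le r_0$. Suppose that the expected number of strings in $\mathcal E$ in the state $\psi_N$ is at most $\theta^2N$. Suppose also that $\mathcal U=Ae^{R}F$, where all factors are functions of the roots and
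\begin{equation*}
A\in\cA_r,\qquad R\in\cA_{r_0},\quad\|R\|\le\theta N,\qquad
F=\prod_{(s,c)\in\mathcal E}g_s(c),\quad|g_s|=1 .
\end{equation*}
Then, as $N\to\infty$, the vector $\mathcal U\psi_N$ is within $2\sqrt\theta+o(1)$ of $\cA_{r'}\psi_N$, where $r'=r+Cr_0\sqrt\theta\log(1/\theta)N$ and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
The Taylor polynomial of $e^R$ of degree $\lceil10\theta N\rceil$ equals $e^R(1+o(1))$, and $Ae^R$ is unitary. It remains to approximate $F$.

Let $\mathcal N\le N$ be the number of strings in $\mathcal E$, and let $m=\lfloor100\theta N\rfloor$. Let $F_m$ be the sum of the elementary symmetric polynomials of degrees $0,\dots,m$ in the numbers $g_s(c)-1$, taken over these strings. By Newton's identities and Lemma \ref{lem:count}, $F_m\in\cA_{mr_0}$. We have $F_m=F$ when $\mathcal N\le m$, and always $|F_m|\le(2eN/m)^m$.

Put $n=\lfloor(4\theta)^{-1/2}\rfloor$, and define a polynomial $y(k)$ of degree $n-1$ by
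\begin{equation*}
y(N\sin^2\varphi)=\frac{\sin^2n\varphi}{n^2\sin^2\varphi}.
\end{equation*}
On $[0,N]$ it takes values in $[0,1]$, and $1-n^2k/(3N)\le y(k)\le N/(n^2k)$. So $y\ge\frac{11}{12}$ for $k\le\theta N$, and $y\le\frac1{12}$ for $k>m$. Let $M=\lceil m\log(2eN/m)\rceil$ and
\begin{equation*}
\Gamma(k)=\sum_{j=M}^{2M}\binom{2M}jy(k)^j(1-y(k))^{2M-j}.
\end{equation*}
Then $0\le\Gamma\le1$ on $[0,N]$. Moreover, $\Gamma\ge1-3^{-M}$ for $k\le\theta N$, and $\Gamma\le3^{-M}$ for $k>m$.

Hence $\tilde F=\Gamma(\mathcal N)F_m$ satisfies $|\tilde F|\le1$ everywhere, and $|\tilde F-F|\le3^{-M}$ when $\mathcal N\le\theta N$. By Markov's inequality, $\|(\tilde F-F)\psi_N\|\le2\sqrt\theta+3^{-M}$. Finally, $\tilde F\in\cA_{(2Mn+m)r_0}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper} in the irrational case}

Fix an admissible $p$ with $D=d_p$ large, and take $x$ divisible by $D-1$. Define a real Schwartz function $f_t$ by
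\begin{equation*}
\hat f_t(\kappa)=\frac{x+\frac i2\kappa t\sin\gamma}{C_p(\kappa)}.
\end{equation*}
By equidistribution, $C_p/(D-1)\to\sinh(\pi\kappa/2)/(\pi\kappa/2)=1/\hat\rho$ as $D\to\infty$, locally uniformly with all derivatives. For large $D$ these functions are bounded below by a fixed multiple of $\cosh\kappa$, and $|C_p^{(k)}|\le(\pi/2)^kC_p$. So $(D-1)/C_p\to\hat\rho$ in the Schwartz space. Therefore
\begin{equation}\label{eq:cost}
\lim_{D\to\infty}\lim_{t\to\infty}\frac{D-1}t\int(f_t)_+=\int w_+=\mathcal H(v).
\end{equation}

Let $F_t(\lambda)=\int_{-\infty}^\lambda f_t$. Its limit at $+\infty$ is the integer $x/(D-1)$. By \eqref{eq:KC} and \eqref{eq:phases}, a string with $|\delta_s|<\omega_p$ contributes $\exp(-i(F_t*K_{p,s})(c))$ to $\mathcal U$.

We approximate $F_t$ by an integer valued step function $J_t$. Cut $[-t^{1/10},t^{1/10}]$ into cells of length of order $t^{-2/3}$. On each cell let $J_t$ take two consecutive integer values on two subintervals, with the same average as $F_t$. Put $J_t=0$ to the left of all cells, and $J_t=x/(D-1)$ to the right.

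Then $G=F_t-J_t$ is $O(t^{1/3})$, has mean zero on each cell, and has negligible tails. So its primitive is $O(t^{-1/3})$, and $G*K_{p,s}=O(t^{-1/3})$ uniformly in $s$. The positive jumps of $J_t$ add up to at most $\int(f_t)_++o(t)$, since there are $o(t)$ cells.

Let $J_t$ have jumps $n_j$ at the points $\lambda_j$, and put
\begin{equation*}
A=\prod_jT_p(\lambda_j)^{-n_j},\qquad R=-i\int G(\lambda)X_p(\lambda)\,d\lambda .
\end{equation*}
By \eqref{eq:range}, $A\in\cA_r$ with $r=(D-1)\int(f_t)_++o(t)$. Also $R\in\cA_{D-1}$ and $\|R\|=O(t^{2/3})$.

The unitary operators $Ae^R$ and $\mathcal U$ receive the same factors from infinite roots and from strings with $|\delta_s|<\omega_p$. Let $\mathcal E$ consist of all strings of the finitely many other types. Their expected number is $o(N)$ by Corollary \ref{cor:block}. So Lemma \ref{lem:poly} applies with $r_0$ depending only on $p$, and with any small $\theta$. Let $t\to\infty$, then $\theta\to0$, and then $D\to\infty$. The claim follows from \eqref{eq:cost}.\qed

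\subsection{Proof of Proposition \ref{prop:upper} in the rational case}

Take $x$ divisible by $P$, so that infinite roots contribute $1$ to $\mathcal U$. They will also contribute $1$ to all products below. Passing to subsequences, we may assume that $x-vt$ converges. There are finitely many types, and we put $r_0=\max_sr_s$.

\subsubsection*{Step 1. An operator that carries $P$ particles}
For $u\in\RR$ and small $\varepsilon>0$, let $B(u)$ be the product of two operators from (T2) with eigenvalue
\begin{equation*}
\frac{Q_\mu(u+\frac{i\eta}2+i\varepsilon)}{Q_\mu(u-\frac{i\eta}2+i\varepsilon)}\cdot
\frac{Q_\mu(u-\frac{i\eta}2-i\varepsilon)}{Q_\mu(u+\frac{i\eta}2-i\varepsilon)} .
\end{equation*}
The two factors have $\delta=\gamma\mp\eta$, and for them $\beta_{d_\mp+1}=0$. By \eqref{eq:range},
\begin{equation}\label{eq:Brange}
B(u)\in\cA_0,\qquad B(u)^*\in\cA_{d_-+d_+}=\cA_P .
\end{equation}

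By Lemma \ref{lem:types}, the only zeros of $Q_\mu$ on the lines $\operatorname{Im}y=\pm\eta/2$ are the points $c\pm i\eta/2$ coming from strings of type $s_\pm$. Let $\Pi_\varepsilon$ be the distribution function of the Cauchy law of width $\varepsilon$, so that $(c-i\varepsilon)/(c+i\varepsilon)=e^{2\pi i\Pi_\varepsilon(c)}$. Put $\iota_s=\pm1$ for $s=s_\pm$, and $\iota_s=0$ for ordinary $s$. Expanding the regular factors in $\varepsilon$, we see that a string $(s,c)$ contributes to $B(u)$ the factor
\begin{equation}\label{eq:Bexp}
\exp\bigl(2\pi i\,\iota_s\Pi_\varepsilon(c-u)+\varepsilon\phi_s(c-u)+O(\varepsilon^2)\bigr),
\end{equation}
uniformly in $c,u$, where $\phi_s\in C_0$. A pair of last strings with a common center contributes $1$, since its set of zeros is $i\eta$-periodic. Hence $\phi_{s_+}=-\phi_{s_-}$. We call a family $(\Phi_s)$ of functions in $C_0$ \emph{balanced} if $\Phi_{s_+}=-\Phi_{s_-}$.

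\subsubsection*{Step 2. The main part of the phase}
Fix a small $\theta$, and choose $c_*$ with $\int_{|c|>c_*}\rho<\theta^2/2$. Let $\mathcal E$ consist of all ordinary strings and of the last strings with $|c|>c_*$. By Corollary \ref{cor:block}, their expected number is at most $\theta^2N$ for large $t$.

Let $W(c)=\int_{-\infty}^cw$. By \eqref{eq:phases} and $\vartheta_\eta'=2\eta\rho$, a last string contributes to $\mathcal U$ the factor
\begin{equation}\label{eq:Ulast}
\exp\Bigl(-\frac{2\pi i\,\iota_s}P\Bigl(tW(c)+(x-vt)\int_{-\infty}^c\rho\Bigr)\Bigr).
\end{equation}
Choose nonnegative $w_1,w_2\in C_c^\infty$, positive on $[-c_*,c_*]$, such that $\int w_1\le\int w_++\theta$ and their primitives from $-\infty$ satisfy $W_1-W_2=W$ on $[-c_*,c_*]$. For $k=1,2$ choose points $u_j^{(k)}$ with $tW_k(u^{(k)}_j)/P=j-\frac12$, for all $j\ge1$ for which this is possible. Take $\varepsilon=\mathsf a/t$ with a large constant $\mathsf a$, and put
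\begin{equation*}
A_1=\prod_jB(u_j^{(1)})^*\prod_jB(u_j^{(2)}).
\end{equation*}
By \eqref{eq:Brange}, $A_1\in\cA_r$ with $r\le t(\mathcal H(v)+\theta)+P$.

The last two terms in the exponent of \eqref{eq:Bexp}, summed over the factors of $A_1$, converge uniformly to the balanced family $\frac{\mathsf a}P(\bar\phi_s*w_1+\phi_s*w_2)$. For the first term, write
\begin{equation*}
\sum_j\Pi_\varepsilon(c-u_j^{(k)})=\frac tPW_k(c)+\frac tP(\Pi_\varepsilon'*W_k-W_k)(c)+(\Pi_\varepsilon'*G_k)(c),
\end{equation*}
where $G_k=\lfloor tW_k/P+\frac12\rfloor-tW_k/P$. Since $t\varepsilon=\mathsf a$, the middle term converges uniformly to a continuous function. This function is a multiple of the normal derivative of the harmonic extension of $W_k$. Near $[-c_*,c_*]$ the function $w_k$ is smooth and positive, so $G_k$ has a primitive of size $O(1/t)$ there. Integrating by parts, we bound the last term on $[-c_*,c_*]$ by $C/\mathsf a+o(1)$, with $C$ independent of $\mathsf a$.

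Compare this with \eqref{eq:Ulast}, and fix $\mathsf a$ large. We conclude that there is a balanced family $\Phi$, independent of $t$, such that for large $t$
\begin{equation}\label{eq:factor}
\mathcal U=A_1\exp\Bigl(\sum_s\mathsf N_s(\Phi_s+e_s)\Bigr)F,\qquad\|e_s\|_\infty\le\theta/3,
\end{equation}
with $F$ as in Lemma \ref{lem:poly}. Here the purely imaginary corrections found on $[-c_*,c_*]$ are extended to compactly supported continuous functions. On $\mathcal E$ the remaining discrepancy is a pure phase, which we put into $F$.

\subsubsection*{Step 3. The bounded correction}
The space $\mathcal G$ is dense in $C_0$. By Lemma \ref{lem:count} and Riemann sums, there is a finite sum with $a_k\in\CC$ and $\lambda_k\in\RR$ such that
\begin{equation*}
\Bigl\|\Phi_s-\sum_ka_kK_{p_k,s}(\cdot-\lambda_k)\Bigr\|_\infty\le\theta/3\quad\text{for all }s.
\end{equation*}
For a large integer $M$ put
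\begin{equation*}
A_2=\prod_k\bigl(T_{p_k}(\lambda_k+ia_k/M)\,T_{p_k}(\lambda_k)^*\bigr)^M .
\end{equation*}
A string contributes $\exp\bigl(\sum_ka_kK_{p_k,s}(c-\lambda_k)+O(1/M)\bigr)$ to $A_2$. Fix $M$ so that the error is at most $\theta/3$. Then $A_2\in\cA_{r_2}$ with $r_2$ independent of $t$.

Now \eqref{eq:factor} takes the form $\mathcal U=A_1A_2e^RF$, where $R=\sum_s\mathsf N_s(e_s')$ and $\|e_s'\|_\infty\le\theta$. By Lemma \ref{lem:count}, $R\in\cA_{r_0}$. Apply Lemma \ref{lem:poly}, let $t\to\infty$, and then let $\theta\to0$.\qed

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the finite systems of Section \ref{sub:finite} we have $\hh=O(t)$. So Proposition \ref{prop:upper} gives $\mathbb E_t(\hh(x)/t-\mathcal H(v))_+\to0$. By Proposition \ref{prop:lower}, the expectation of the negative part also tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strings}]
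By Section \ref{sub:finite}, we may work with the state $\varrho_I$ of Section \ref{sec:lower}. Theorem \ref{thm:main} and Proposition \ref{prop:lower} give $\mathfrak D=0$ for every subsequential limit. Hence $\ee=0$, and \eqref{eq:balance} gives $\nn=w_+$. This proves all the claims in the sense of vague convergence. The total mass of $t^{-1}\sum_sd_sn_s^t$ is at most $\mathbb E_t\hh(x)/t$, which tends to $\int w_+$. So no mass escapes, and the convergence is weak.
\end{proof}

\end{document}
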